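\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\KK{\mathbb{K}}
\newcommand\NN{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\VV{\mathbb{V}}
\newcommand\WW{\mathbb{W}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cO{\mathcal{O}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\fa{\mathfrak{a}}
\newcommand\oS{\overline{S}}
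\newcommand\oK{\overline{K}}
\newcommand\lra{\longrightarrow}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Moduli of Calabi-Yau Pairs with Maximal Boundary]{Moduli of Calabi-Yau Pairs: Quasi-Affineness\\ and Large Complex Structure Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety, $E$ a simple normal crossing anticanonical divisor with a $0$-stratum, and $\Theta$ an ample divisor containing no $0$-stratum. When $(X,E)$ is toric, the moduli space of such triples is compactified by a Chow quotient. Hacking, Keel, and Yu conjecture that its stable pair compactification is always covered by a toric variety. We prove two predictions of this picture in every dimension, with no further hypotheses: the moduli space is quasi-affine, and $(X,E)$ has a large complex structure limit.
\end{abstract}
\maketitle

\tableofcontents

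\section{Introduction}
All varieties in this paper are defined over $\CC$.

The Chow quotients of Kapranov, Sturmfels, and Zelevinsky \cite{KSZ} are toric varieties which solve moduli problems. Up to normalization, they parameterize stable log maps, by a theorem of Chen and Satriano \cite{CS} for tori of rank one and of Ascher and Molcho \cite{AM} in general. They also parameterize stable toric pairs, by work of Alexeev \cite{Al}. Hacking, Keel, and Yu \cite{HKY} propose that the toric geometry of the last of these moduli spaces comes from the Calabi-Yau condition, and that it persists when the objects have no torus action at all. In this paper we show that two basic features of these Chow quotients do persist.

We first describe the moduli problem. A \emph{stratum} of a simple normal crossing (snc) divisor is a connected component of an intersection of its components, and a \emph{$0$-stratum} is one of dimension zero. A \emph{maximal Calabi-Yau pair} $(X,E)$ consists of a connected smooth projective variety $X$ of dimension $n\geq1$ and an snc divisor $E\in|-K_X|$, with labeled components, which has a $0$-stratum. Let $Q$ be a connected component of the coarse moduli space of triples $(X,E,\Theta)$, where $(X,E)$ is such a pair and $\Theta$ is an effective ample divisor containing no $0$-stratum of $E$. For small $\epsilon>0$ the pair $(X,E+\epsilon\Theta)$ is stable, and this gives a compactification $\overline{Q}$. Conjecture 1.2 of \cite{HKY} asserts that $\overline{Q}$ has a finite cover by a complete toric variety.

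If $(X,E)$ is toric with torus $T$, then the cover is the normalized Chow quotient $|\Theta|//T$. The conjecture is also known for surfaces, by a theorem of Alexeev, Arg\"uz, and Bousseau \cite{AAB}. Their proof starts from the fact that $X\smallsetminus E$ contains a dense torus. This fails in higher dimension, where $X$ need not even be rational \cite{Kal}, and no general description of $Q$ is known.

In the toric case, $\Theta$ avoids the $0$-strata exactly when its coefficients at the vertices of the moment polytope are non-zero. These conditions define an affine variety. Our first main result is the general form of this observation:
\begin{theorem}
\label{thm:qa}
$Q$ is quasi-affine.
\end{theorem}
\begin{remark}
In particular, $Q$ contains no complete curves. The existence of a $0$-stratum is essential: if $E\subset\PP^2$ is a smooth cubic, then $\Theta$ can move in the complete family of all lines.
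\end{remark}

The second feature concerns the torus fixed points of $|\Theta|//T$. Among them are the \emph{large complex structure limits} of mirror symmetry, at which exponentials of periods form a full system of coordinates; see \cite{Mo, De}. To formulate this for any maximal Calabi-Yau pair, let $U=X\smallsetminus E$ and let $\Omega$ be a generator of $H^0(X,K_X+E)$. Let $\gamma\in H_n(U,\ZZ)$ be the class of a small real torus around a $0$-stratum. Then we have:
\begin{theorem}
\label{thm:lcsl}
Every maximal Calabi-Yau pair $(X,E)$ has a large complex structure limit. That is, let $m=\dim H^1(X,T_X(-\log E))$. There is a family of pairs deformation equivalent to $(X,E)$ over a punctured polydisc
\[
\{(q_1,\dots,q_m)\mid 0<|q_j|<\delta\}
\]
whose Kodaira-Spencer map is everywhere an isomorphism, and there are multivalued flat classes $\gamma_1,\dots,\gamma_m\in H_n(U_q,\QQ)$, such that
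\[
q_j=\exp\Big(2\pi\sqrt{-1}\int_{\gamma_j}\Omega\Big/\int_{\gamma}\Omega\Big).
\]
The family is pulled back from an algebraic one. If $n=3$, the limit mixed Hodge structure on $H^3(U_q)$ is Hodge-Tate.
\end{theorem}
\begin{remark}
Compact Calabi-Yau manifolds need not have such a limit \cite{Ro}. For surfaces, Theorem \ref{thm:lcsl} follows from the description of the period map in \cite{GHK}. For smoothings built from a given toric degeneration, periods of this kind are computed in \cite{RS}. Theorem \ref{thm:lcsl} assumes no degeneration to begin with.
\end{remark}

We deduce Theorem \ref{thm:lcsl} from a statement about arbitrary families. A \emph{transverse triple} $(X,E,\Theta)$ consists of a maximal Calabi-Yau pair and an effective divisor $\Theta$, possibly zero and not necessarily ample, such that $E+\Theta$ is a reduced snc divisor. Families of transverse triples are required to be projective, with all strata smooth over the base. If $\oS$ is a smooth projective compactification of a variety $S$ and $\oS\smallsetminus S$ is an snc divisor, we call the $0$-strata of this divisor \emph{corners}.
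\begin{theorem}
\label{thm:corner}
Let $S$ be a smooth quasi-projective variety of dimension $m$, carrying a family of transverse triples whose Kodaira-Spencer map is generically injective. After replacing $S$ by a finite \'etale cover, every snc compactification of $S$ has a corner with the following property. There are classes $\gamma_j\in H_n(U,\Theta\cap U;\QQ)$ on a nearby fiber on which the local monodromies $T_1,\dots,T_m$ act by
\[
T_i\gamma_j=\gamma_j+\delta_{ij}\gamma,
\]
and the associated functions $q_1,\dots,q_m$ are local coordinates at the corner which define the boundary.
\end{theorem}
\begin{remark}
Theorem \ref{thm:corner} applies to the universal family over any \'etale chart of the transverse locus in the moduli stack of triples. This locus is dense whenever $|\Theta|$ is base point free. We do not prove the conjecture of \cite{HKY} itself, nor the weaker conjecture that $Q$ is unirational.
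\end{remark}

Theorem \ref{thm:qa} is proved in Section \ref{sec:qa}. The key point is Proposition \ref{prop:constant}: the leading exponents of sections at a $0$-stratum are the same for \emph{every} member of the family. We deduce this from the invariance of log plurigenera, an idea used for Fano varieties by Blum, Liu, and Xu \cite{BLX}; the same valuations on a single Calabi-Yau pair are studied in \cite{BL}. In Section \ref{sec:periods} we attach an extension of variations of mixed Hodge structure to a family of triples. In Section \ref{sec:corners} we show that the $m$-th power of its extension class is non-zero and, for reasons of weight, must be detected at a corner. This proves Theorems \ref{thm:lcsl} and \ref{thm:corner}. For extensions of $\QQ(0)$ by $\QQ(1)^r$, the conclusion is the dimension theorem of Bieri and Groves \cite{BG}. Over a curve, it amounts to the fact that higher normal functions are determined by their singularities; see \cite[\S5]{GK}. With constant coefficients, the relation between top weight cohomology and corner residues is developed by Brown and Dupont \cite{BD}. The deformation theory we need is collected in Appendix \ref{sec:smooth}.

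\medskip
\noindent\textbf{Prerequisites:} We use standard properties of moduli of stable pairs and of mixed Hodge modules. The results we take from these theories are stated in Sections \ref{sec:qa} and \ref{ss:review}.

\section{Leading exponents and quasi-affineness}
\label{sec:qa}
In this section, $\cQ$ denotes the moduli stack with coarse space $Q$. It is a smooth separated Deligne-Mumford stack of finite type, by Proposition \ref{prop:smooth}. Let $S\to\cQ$ be a connected finite \'etale cover over which all strata of the universal boundary have connected fibers, and let
\[
\pi:(\cX,\cE,\Theta)\lra S
\]
be the universal family. We write $L=\cO_\cX(\Theta)$. Fix a section $p:S\to\cX$ which is a $0$-stratum in each fiber, and let $\cE_1,\dots,\cE_n$ be the components of $\cE$ containing it.

\begin{lemma}
\label{l:torsion}
The line bundles $p^*L$ and $\omega_{\cX/S}(\cE)$ are trivial, and each $p^*\cO(\cE_i)$ is torsion.
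\end{lemma}
\begin{proof}
The equation of $\Theta$ trivializes $p^*L$. The bundle $\omega_{\cX/S}(\cE)$ is trivial on the fibers of $\pi$, so it is the pullback of its restriction along $p$. This restriction is trivialized by the iterated residue.

Let $\cC$ be the component of $\bigcap_{j\neq i}\cE_j$ containing $p$, where $j$ ranges over $1,\dots,n$. By adjunction, the $0$-strata on a fiber of $\cC$ form a reduced anticanonical divisor, which is non-empty. Hence $\cC$ is a $\PP^1$-bundle over $S$ containing exactly two $0$-strata $p$ and $p'$. Therefore $\cC\smallsetminus p'$ is the total space of the normal bundle $N=p^*\cO(\cE_i)$ of $p$ in $\cC$.

Since $\Theta$ is ample and avoids $p$ and $p'$, the scheme $\Theta\cap\cC$ is finite and flat of some degree $d>0$ over $S$, and it lies in the complement of the zero section of $N$. Thus the pullback of $N$ to $\Theta\cap\cC$ has a nowhere vanishing section. The norm of this section trivializes $N^{\otimes d}$.
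\end{proof}

For $k>0$, let $M_k=L^{\otimes k}(-\cE)$ and $\cH_k=\pi_*M_k$. On each fiber $M_k$ is linearly equivalent to $K_X+k\Theta$. By Kodaira vanishing, $\cH_k$ is a vector bundle whose formation commutes with base change. From now on, $k$ is large enough that $L^{\otimes k}$ is $\pi$-generated.

Let $w\in\ZZ_{>0}^n$ be primitive and let $x_i$ be a local equation of $\cE_i$. For $a\geq0$, let $\fa_a\subset\cO_\cX$ be the ideal, trivial away from $p$, which is generated along $p$ by the monomials $x^u$ with $\langle w,u\rangle\geq a$. It does not depend on the choice of the $x_i$, and
\begin{equation}
\label{eq:graded}
\fa_a/\fa_{a+1}\simeq\bigoplus_{u\in\NN^n,\ \langle w,u\rangle=a}p^*\cO\Big(-\sum u_i\cE_i\Big).
\end{equation}
In particular, $\cO_\cX/\fa_a$ is finite and flat over $S$.

We use the following theorem of Hacon, McKernan, and Xu \cite[Thm 1.8(1)]{HMX}. Let $\cY\to B$ be a smooth projective morphism of smooth varieties, and let $\Delta$ be a $\QQ$-divisor with coefficients in $[0,1)$ which is big over $B$ and whose support is snc over $B$. If $r>0$ and $r\Delta$ is integral, then $h^0(\cY_b,r(K_{\cY_b}+\Delta_b))$ is independent of $b\in B$.

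\begin{proposition}
\label{prop:constant}
The dimension of $H^0(\cX_s,\fa_a\cdot M_k|_{\cX_s})$ is independent of $s\in S$.
\end{proposition}
\begin{proof}
The question is \'etale local, so we may assume that $S$ is a smooth affine variety and shrink it around a given point. The monomial valuation with weights $w$ is the order of vanishing along a divisor $F$ on a model
\[
\mu:\cY\lra\cX
\]
obtained by successively blowing up strata of the boundary. Indeed, a sequence of star subdivisions of $\NN^n$, prescribed by the Euclidean algorithm, produces the ray through $w$. The reduced preimage $\cE_\cY$ of $\cE$ is snc over $S$ and contains $F$, and $K_\cY+\cE_\cY$ is trivial on the fibers. Let
\[
A=\mu^*\cE+aF.
\]
This is an effective divisor whose support is all of $\cE_\cY$. The space in the statement is $H^0(\cY_s,\mu^*L^{\otimes k}(-A)|_{\cY_s})$.

By Bertini's theorem, after shrinking $S$ there is a divisor $G\in|\mu^*L^{\otimes k}|$ such that $\cE_\cY+G$ is snc over $S$. Choose an integer $r$ larger than all coefficients of $A$, and put
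\[
\Delta=\cE_\cY-\tfrac1rA+\tfrac1rG.
\]
All coefficients of $\Delta$ lie in $(0,1)$, and $\Delta$ is big over $S$ because $G$ is. On each fiber we have
\[
r(K_{\cY_s}+\Delta_s)\sim G_s-A_s.
\]
The result now follows from the theorem quoted above.
\end{proof}

\begin{proposition}
\label{prop:flag}
$\cH_k$ has a filtration by subbundles whose successive quotients are torsion line bundles.
\end{proposition}
\begin{proof}
Since $S$ is of finite type, there is an integer $c$ such that no non-zero section of $M_k$ on a fiber vanishes to order greater than $c$ at $p$. Choose a primitive $w$ such that $\max w_i\leq2\min w_i$ and such that $\langle w,-\rangle$ is injective on the finite set
\[
\Big\{u\in\NN^n\ \Big|\ \sum u_i\leq 2c\Big\}.
\]
Let $\cH_k^a$ be the kernel of the map of vector bundles
\[
\cH_k\lra\pi_*(M_k/\fa_aM_k).
\]
This map has constant rank by Proposition \ref{prop:constant}. As $S$ is reduced, $\cH_k^a$ is a subbundle whose formation commutes with passage to fibers. Hence the map of vector bundles
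\begin{equation}
\label{eq:leading}
\cH_k^a/\cH_k^{a+1}\lra p^*M_k\otimes\fa_a/\fa_{a+1}
\end{equation}
is injective on every fiber.

Suppose that the source of \eqref{eq:leading} is non-zero. Then $a\leq c\max w_i$, by the choice of $c$. Any $u\in\NN^n$ with $\langle w,u\rangle=a$ therefore has $\sum u_i\leq2c$, and so there is at most one such $u$. By \eqref{eq:graded}, the target of \eqref{eq:leading} has rank at most one. Thus \eqref{eq:leading} is an isomorphism of line bundles, and its target is torsion by Lemma \ref{l:torsion}.
\end{proof}

Recall that the \emph{CM line bundle} of a family $(\cX,B)\to S$ of $n$-dimensional stable pairs is the $\QQ$-line bundle given by the Deligne pairing of $n+1$ copies of $K_{\cX/S}+B$. It descends to an ample $\QQ$-line bundle on the coarse moduli space of stable pairs, which is projective \cite{KP, PX}.

\begin{proof}[Proof of Theorem \ref{thm:qa}]
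Let $\lambda$ be the Deligne pairing of $n+1$ copies of $L$. The determinant of cohomology is a polynomial functor of degree $n+1$ on line bundles, and its $(n+1)$-st difference is the Deligne pairing \cite[Appendix A]{BE}. Therefore
\[
\lambda\simeq\bigotimes_{i=0}^{n+1}(\det\cH_{k+i})^{\otimes(-1)^{n+1-i}\binom{n+1}{i}},
\]
which is torsion by Proposition \ref{prop:flag}. Since $\omega_{\cX/S}(\cE)$ is trivial, the CM line bundle of $(\cX,\cE+\epsilon\Theta)$ is $\epsilon^{n+1}\lambda$. Taking norms along $S\to\cQ$, we see that the CM line bundle is torsion on $\cQ$, and hence on $Q$.

On the other hand, the map from $Q$ to the moduli space of stable pairs is separated and quasi-finite, so the CM line bundle is ample on $Q$. We conclude that $\cO_Q$ is ample, which means that $Q$ is quasi-affine.
\end{proof}

\section{Periods associated to Calabi-Yau pairs}
\label{sec:periods}
The purpose of this section is to reduce Theorem \ref{thm:corner} to a question about local monodromy, which we do in Lemma \ref{l:coordinates}.

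\subsection{Review of variations of mixed Hodge structure}
\label{ss:review}
By a \emph{variation} we mean an admissible graded-polarizable variation of rational mixed Hodge structure. A \emph{Hodge class} in a mixed Hodge structure $H$ is the image of $1$ under a morphism $\QQ(0)\to H$. By strictness of morphisms, a Hodge class which lies in $W_{-1}H$ is zero.

Let $j:S\to\oS$ be a smooth projective compactification with snc boundary $D$. We regard $\oS$ as the stratum of codimension zero. For a stratum $Z$, we let $Z^\circ$ be the complement in $Z$ of all smaller strata. Let $\WW$ be a variation on $S$ with unipotent monodromy along $D$, and let $(\cW,\nabla)$ be Deligne's canonical extension of the associated flat bundle to $\oS$. We use the following facts from \cite{Kas} and \cite[\S\S2--4]{Sa}.
\begin{enumerate}
\item[(H1)] Variations are the smooth mixed Hodge modules. They are closed under tensor products and subquotients. The class in $H^1(S,\WW)$ of an extension of $\QQ(0)$ by $\WW$ is a Hodge class, and cup products of Hodge classes are Hodge classes.

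\item[(H2)] The Hodge filtration extends to a filtration $F$ of $\cW$ by subbundles, and each $F^p\cW$ is an exact functor of $\WW$. The complex $\Omega^\bullet_{\oS}(\log D)\otimes\cW$ computes $H^*(S,\WW_\CC)$. The spectral sequence of its filtration by the subcomplexes $\Omega^\bullet_{\oS}(\log D)\otimes F^{p-\bullet}\cW$ degenerates at $E_1$.

\item[(H3)] Let $Z$ be a stratum of codimension $k$ and let $x\in Z^\circ$. The fiber $\cW_x$ underlies a limit mixed Hodge structure $W_x$, and the logarithms of the local monodromies are morphisms $N_1,\dots,N_k:W_x\to W_x(-1)$. The restriction of $R^bj_*\WW$ to $Z^\circ$ is a variation, whose stalk at $x$ is the $b$-th cohomology of the Koszul complex
\[
W_x\lra W_x(-1)^{\oplus k}\lra\cdots\lra W_x(-k).
\]
For $b=k$, its canonical extension to $Z$ is the cokernel of the residues of $\nabla$ on $\cW|_Z$, with the induced Hodge filtration twisted by $(-k)$.

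\item[(H4)] If a variation on a smooth variety has weights at most $w$, then its $a$-th compactly supported cohomology has weights at most $w+a$.
\end{enumerate}
We will also use the following consequence of Hodge symmetry. If $F^{c+1}\cW=0$, then every Hodge type $(p,q)$ of $W_x$ has $p\leq c$, and hence also $q\leq c$. Thus
\begin{equation}
\label{eq:weights}
F^{c+1}\cW=0\quad\Longrightarrow\quad W_x\text{ has weights at most }2c\text{ for all }x\in\oS.
\end{equation}

\subsection{The period extension of a family}
Consider a family of transverse triples over a smooth quasi-projective variety $S$ of dimension $m$. The groups
\[
H^n(U,\Theta\cap U;\QQ(n))
\]
form a variation $\VV$ on $S$, by (H1) and the stability of mixed Hodge modules under direct images. We replace $S$ by a finite \'etale cover over which the monodromy on the integral lattice of $\VV$ is trivial modulo $3$, and over which there is a section by $0$-strata of $E$. The local monodromies at infinity are quasi-unipotent and trivial modulo $3$, so they are unipotent for every snc compactification. Fix one such compactification $\oS$.

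The iterated residue at the chosen $0$-stratum is given by $(2\pi\sqrt{-1})^{-n}\int_\gamma$. It defines a morphism of variations, which we again denote by $\gamma:\VV\to\QQ(0)$. The Hodge filtration on a fiber $V$ of $\VV$ has graded pieces
\begin{equation}
\label{eq:hodge}
\gr_F^{-i}V=H^i\big(X,\Omega^{n-i}_X(\log(E+\Theta))(-\Theta)\big).
\end{equation}
In particular, $F^0V=H^0(X,K_X+E)$ is a line, and $\gamma$ is non-zero on it. We obtain an exact sequence of variations
\begin{equation}
\label{eq:extension}
0\lra\KK\lra\VV\stackrel{\gamma}{\lra}\QQ(0)\lra0.
\end{equation}
Writing $\cK$ and $\cV$ for the canonical extensions, we have $F^0\cK=0$. Let $e\in H^1(S,\KK)$ be the class of \eqref{eq:extension}.

By (H2), there is a unique section $\Omega$ of $F^0\cV$ over $\oS$ with $\gamma(\Omega)=1$. Since $\gamma$ is flat, Griffiths transversality shows that
\[
\tau:=\nabla\Omega\in H^0\big(\oS,\Omega^1_{\oS}(\log D)\otimes F^{-1}\cK\big).
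\]
The form $\tau$ is closed and, up to a sign convention, represents $e$. We also view it as a map $T_{\oS}(-\log D)\to F^{-1}\cK$.

\begin{lemma}
\label{l:torelli}
At every point of $S$, there is an isomorphism of the fiber of $F^{-1}\cK$ with $H^1(X,T_X(-\log(E+\Theta)))$ which identifies $\tau$ with the Kodaira-Spencer map.
\end{lemma}
\begin{proof}
By \eqref{eq:extension}, the map $F^{-1}\cK\to\gr_F^{-1}\cV$ is an isomorphism. The graded Gauss-Manin connection is cup product with the Kodaira-Spencer class; see \cite[\S1.4]{Katz}. Since $\Omega$ generates the line bundle $\Omega_X^n(\log(E+\Theta))(-\Theta)$, contraction with $\Omega$ is an isomorphism
\[
T_X(-\log(E+\Theta))\lra\Omega^{n-1}_X(\log(E+\Theta))(-\Theta).
\]
Now take $H^1$ and use \eqref{eq:hodge}.
\end{proof}

\subsection{Tropical periods at a corner}
Let $x$ be a corner of $\oS$ and let $t_1,\dots,t_m$ be local coordinates at $x$ which define $D$. Let $K_x\subset V_x$ be the limit mixed Hodge structures of $\KK\subset\VV$. We view their elements as multivalued flat sections near $x$. By \eqref{eq:weights}, $K_x$ has weights at most $-2$. Let
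\[
\oK_x
\]
be its quotient of weight $-2$, which is purely of type $(-1,-1)$. The local monodromies $T_i$ act trivially on $\oK_x$, because the $N_i$ lower weights.

Choose a rational vector $v\in V_x$ with $\gamma(v)=1$, and let $\rho_i\in\oK_x$ be the image of $T_iv-v$. It does not depend on $v$.

\begin{definition}
We call $\rho_1,\dots,\rho_m$ the \emph{tropical periods} at $x$. The corner $x$ is \emph{maximal} if they are linearly independent.
\end{definition}

\begin{lemma}
\label{l:coordinates}
A maximal corner has the property stated in Theorem \ref{thm:corner}. Moreover, the Kodaira-Spencer map is injective at all points of $S$ near such a corner.
\end{lemma}
\begin{proof}
Choose rational linear forms $\ell_j$ on $\oK_x$ with $\ell_j(\rho_i)=-\delta_{ij}$. Let $\gamma_j$ be the linear form on $V_x$ which vanishes on $v$ and is given by $\ell_j$ on $K_x$. It is $(2\pi\sqrt{-1})^{-n}$ times integration over a class in $H_n(U,\Theta\cap U;\QQ)$. Evaluating on $v$ and on $K_x$, we find
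\[
T_i\gamma_j=\gamma_j\circ T_i^{-1}=\gamma_j+\delta_{ij}\gamma.
\]
By the definition of the canonical extension,
\[
\gamma_j-\frac{\log t_j}{2\pi\sqrt{-1}}\,\gamma
\]
is then a holomorphic section of $\cV^\vee$ near $x$. Its value on $\Omega$ is holomorphic at $x$. Hence $q_j=\exp(2\pi\sqrt{-1}\,\gamma_j(\Omega))$ is the product of $t_j$ with a unit, as required. Finally, $2\pi\sqrt{-1}\,\gamma_j(\tau)=dq_j/q_j$. These $m$ forms are independent near $x$, so $\tau$ is injective there, and Lemma \ref{l:torelli} gives the last assertion.
\end{proof}

\section{Corners as large complex structure limits}
\label{sec:corners}
We keep the notation of Section \ref{sec:periods}. The closure of every orbit in a complete toric variety contains a fixed point. To prove Theorem \ref{thm:corner}, we establish the following analogue.

\begin{proposition}
\label{prop:corner}
Let $Z$ be a stratum of $\oS$. If $\tau:T_{\oS}(-\log D)\to F^{-1}\cK$ is injective on the fiber at some point of $Z$, then $Z$ contains a maximal corner.
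\end{proposition}

The proof rests on two lemmas. In both, $S$ is any smooth variety of dimension $m$ with a compactification as in Section \ref{ss:review}, and $\WW$ is a variation on $S$ with unipotent local monodromy such that
\begin{equation}
\label{eq:top}
F^{1-m}\cW=0.
\end{equation}

\begin{lemma}
\label{l:inject}
The map $H^0(\oS,\Omega^m_{\oS}(\log D)\otimes F^{-m}\cW)\to H^m(S,\WW_\CC)$ is injective.
\end{lemma}
\begin{proof}
By \eqref{eq:top}, the subcomplex $\Omega^\bullet_{\oS}(\log D)\otimes F^{-\bullet}\cW$ is concentrated in degree $m$. The source of the map is therefore its $m$-th hypercohomology, and the claim follows from the degeneration in (H2).
\end{proof}

\begin{lemma}
\label{l:weight}
Let $Z$ be a stratum of $\oS$. A Hodge class in $H^m(Z,Rj_*\WW|_Z)$ which restricts to zero at every corner in $Z$ is zero.
\end{lemma}
\begin{proof}
Let $P$ be the set of corners in $Z$. The class lies in the image of
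\[
H^m_c(Z\smallsetminus P,Rj_*\WW),
\]
so it is enough to show that this group has negative weights. Stratifying $Z\smallsetminus P$ and truncating $Rj_*\WW$ on each stratum, we see that it is an iterated extension of subquotients of the mixed Hodge structures
\[
H^a_c(Y^\circ,R^bj_*\WW),\qquad a+b=m,
\]
where $Y\subset Z$ is a stratum of codimension $k<m$ in $\oS$. By (H3), only terms with $b\leq k$ occur, and the stalks of $R^bj_*\WW$ on $Y^\circ$ are subquotients of direct sums of $W_y(-b)$. By \eqref{eq:weights} and \eqref{eq:top}, these stalks have weights at most $2b-2m$. By (H4), the displayed group has weights at most
\[
a+2b-2m=b-m<0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:corner}]
Let $\WW=\bigwedge^m\KK$. Since $F^0\cK=0$, condition \eqref{eq:top} holds and $F^{-m}\cW=\bigwedge^mF^{-1}\cK$. By (H1), the cup power
\[
e^m\in H^m(S,\WW)
\]
is a Hodge class. Up to sign, it is represented by
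\[
\tau^m\in H^0\big(\oS,\Omega^m_{\oS}(\log D)\otimes F^{-m}\cW\big).
\]
This section is $m!$ times the $m$-th exterior power of the map $\tau$. It is therefore non-zero exactly at the points where $\tau$ is injective. We assume that $Z$ contains no maximal corner, and show that $\tau^m$ vanishes along $Z$.

We first claim that $e^m$ restricts to zero at each corner $x\in Z$. By (H3), the stalk $(R^mj_*\WW)_x$ is the space of monodromy coinvariants of $(\bigwedge^mK_x)(-m)$. It surjects onto $(\bigwedge^m\oK_x)(-m)$, and the kernel of this surjection has negative weights. On a punctured polydisc around $x$, the local system $\KK$ has the constant quotient $\oK_x$. The image of $e$ in the cohomology of this quotient is the homomorphism $\ZZ^m\to\oK_x$ which sends the $i$-th generator to $\rho_i$. Hence the image of $e^m$ in $\bigwedge^m\oK_x$ is a multiple of
\[
\rho_1\wedge\dots\wedge\rho_m,
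\]
which is zero because $x$ is not maximal. So the restriction of $e^m$ to $x$ is a Hodge class of negative weight. This proves the claim.

By Lemma \ref{l:weight}, $e^m$ restricts to zero in $H^m(Z,Rj_*\WW|_Z)$. Let $k$ be the codimension of $Z$ and let $\WW_Z=R^kj_*\WW|_{Z^\circ}$. This is the top cohomology sheaf of $Rj_*\WW|_{Z^\circ}$, so we have a map
\[
H^m(Z,Rj_*\WW|_Z)\lra H^{m-k}(Z^\circ,\WW_Z).
\]
It sends the class of a logarithmic form to the class of its iterated residue along $Z$. By (H3), the residue of $\tau^m$ is a logarithmic form of top degree on $Z$, with values in the step $F^{k-m}$ of the canonical extension of $\WW_Z$, and the next step $F^{k-m+1}$ is zero. We may therefore apply Lemma \ref{l:inject} to $\WW_Z$ on the $(m-k)$-dimensional variety $Z^\circ$. Since the class of the residue is zero, so is the residue itself.

This says that at each $z\in Z^\circ$, the form $\tau^m$ takes its value in
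\[
F^{-m}W_z\cap\sum_{i=1}^kN_iW_z.
\]
But $\sum N_iW_z$ is the image of a morphism of mixed Hodge structures $W_z(1)^{\oplus k}\to W_z$, and $F^{-m}(W_z(1))=F^{1-m}W_z=0$. By strictness, the intersection is zero. Hence $\tau^m$ vanishes along $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corner}]
By Lemma \ref{l:torelli}, $\tau$ is injective at a general point of $S$. Proposition \ref{prop:corner} with $Z=\oS$ gives a maximal corner, and we conclude by Lemma \ref{l:coordinates}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lcsl}]
By Proposition \ref{prop:versal}, $(X,E)$ is a fiber of a family over a smooth quasi-projective variety $S$ of dimension $m$ whose Kodaira-Spencer map is an isomorphism. Take $\Theta=0$ and pass to the finite \'etale cover used above. Let $x$ be a maximal corner of an snc compactification. By Lemma \ref{l:coordinates}, the restriction of the family to a punctured polydisc around $x$, in the coordinates $q_j$, has the required periods.

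It remains to prove the last assertion. By Lemma \ref{l:torelli}, $F^{-1}K_x$ has dimension $m$. On the other hand, $\oK_x$ is of type $(-1,-1)$ and has dimension at least $m$. Hence $K_x$ has no Hodge types $(-1,q)$ or $(q,-1)$ with $q\neq-1$. If $n=3$, then $\gr_F^{-3}V=H^3(X,\cO_X)$ is dual to $H^0(X,K_X)=0$. So all Hodge types of $K_x$ have $p,q\in\{-1,-2\}$, and only $(-1,-1)$ and $(-2,-2)$ remain. Thus $V_x$ is Hodge-Tate.
\end{proof}

\appendix
\section{Calabi-Yau pairs have smooth moduli}
\label{sec:smooth}
We record here the standard facts about deformations which were used above. Let $(X,E)$ be a maximal Calabi-Yau pair. Then $X$ is rationally connected \cite[Prop 19]{KX}, so $H^i(X,\cO_X)=0$ for $i>0$. The deformations of $X$ together with the components of $E$ have tangent space $H^1(X,T_X(-\log E))$. They are unobstructed, by the logarithmic Bogomolov-Tian-Todorov theorem \cite{KKP, LRW}.

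\begin{proposition}
\label{prop:versal}
$(X,E)$ is a fiber of a family of maximal Calabi-Yau pairs over a smooth connected affine variety whose Kodaira-Spencer map is everywhere an isomorphism.
\end{proposition}
\begin{proof}
Since $H^2(X,\cO_X)=0$, an ample line bundle extends to the formal miniversal deformation. By Grothendieck's existence theorem and Artin's algebraization theorem, this deformation comes from a projective family over a smooth affine variety. After shrinking the base, all strata are smooth over it. Since $H^1(X,\cO_X)=0$, the log canonical bundles of the fibers remain trivial. By \eqref{eq:hodge}, the dimension of $H^1(T(-\log E))$ is the rank of a Hodge bundle, so it is constant. The Kodaira-Spencer map is an isomorphism at the given point, and hence in a neighborhood of it.
\end{proof}

\begin{proposition}
\label{prop:smooth}
$\cQ$ is a smooth separated Deligne-Mumford stack of finite type.
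\end{proposition}
\begin{proof}
The Hilbert polynomials of $X$ and of the components of $E$ are constant on $\cQ$, so it is of finite type by Matsusaka's theorem. We may thus choose a single rational $\epsilon>0$ for which all the pairs $(X,E+\epsilon\Theta)$ are stable. Isomorphism schemes of stable pairs are finite, so $\cQ$ is separated and Deligne-Mumford.

Since $H^1(X,\cO_X)=H^2(X,\cO_X)=0$, the line bundle $L=\cO_X(\Theta)$ extends uniquely to every infinitesimal deformation of $(X,E)$. We have $L\simeq\cO_X(K_X+E)\otimes L$, so Kodaira vanishing on the strata of $E$ and on $X$ gives $H^1(X,L)=0$. Hence the section defining $\Theta$ extends as well. As $(X,E)$ is unobstructed, $\cQ$ is smooth.
\end{proof}

\end{document}
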